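# Likelihood Ratio Inference under Convexity Restrictions of Any Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies inference at a point for a regression function whose $k$th derivative is nonnegative, where $k\ge2$. We show that the likelihood ratio statistic for the value of the function, or of a derivative of order at most $k-2$, has a continuous limit law free of nuisance parameters. For $k=2$ this proves a conjecture of Doss (2019). The proof expresses the statistic through finite differences of an optimal value functional, which depend on the fit at one point only. The argument also gives the pointwise rate $n^{-k/(2k+1)}$ and the limit law of the estimator for every $k$, both in regression and for $k$-monotone densities. In particular, it solves the gap problem of Balabdaoui and Wellner (2007).

## 1 Introduction

Shape restrictions make it possible to estimate a function without choosing a bandwidth; see, e.g., Hildreth (1954), Mammen (1991), and Groeneboom, Jongbloed and Wellner (2001a,b). Inference is harder than estimation, because the limit law of the estimator involves an unknown derivative. For monotone functions, Banerjee and Wellner (2001) removed this difficulty by showing that the likelihood ratio statistic is asymptotically pivotal.

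The corresponding question for convex functions was posed by Doss (2019). He found the local limit of the estimator constrained to take a given value, conjectured that the likelihood ratio statistic is pivotal, and gave a partial proof. The obstacle is that the statistic sums over the whole sample, while the limit theory describes only a shrinking neighborhood. Doss and Wellner (2019) obtained a pivotal limit for a different constraint, the mode of a log-concave density. Deng, Han and Sen (2023) obtained pivots from a different statistic. As far as we know, the conjecture has remained open.

For restrictions of order $k\ge3$, even the pointwise theory of the estimator is incomplete. Balabdaoui and Wellner (2007) reduced it to the *gap problem*, which is to show that the knots of the estimator near a point are $O_{\mathbb P}(n^{-1/(2k+1)})$ apart. Their solution was conditional on a conjectured bound for Hermite spline interpolation. Balabdaoui, Foucart and Wellner (2013) showed that this bound is false and suggested a way around it. We know of no complete proof for general $k$.

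We settle both problems. Our treatment of the first shares a viewpoint with Li, Song and Sun (2022). They eliminate a nuisance parameter by an infimum and study the resulting optimal value instead of the nuisance estimator. Following Hong and Li (2018) and Chen and Fang (2019), they learn about this value from its finite differences along perturbations of the data. Here the nuisance parameter is the whole function, and we perturb the data at a single point. The likelihood ratio statistic is exactly a transform of the resulting finite difference. That difference depends only on the perturbed fit at the point, so the sum over distant observations never has to be estimated.

It remains to control the perturbed fit locally. We do this with a cutoff energy inequality iterated over scales, a technique borrowed from elliptic regularity theory (see Giaquinta, 1983). No Hermite interpolation is needed. The dual function $H$ used below is due to Groeneboom, Jongbloed and Wellner (2001a,b). Lagrange multipliers were used for monotone likelihood ratios by Groeneboom and Jongbloed (2015).

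The results are as follows: (i) the statistic is asymptotically pivotal for every $k\ge2$; (ii) its limit law is continuous, so the test has exact asymptotic level; (iii) the confidence intervals need no tuning parameter and shrink at the rate of the estimator; (iv) the errors need only a finite variance; (v) the pointwise limit theory holds for every $k$, also for densities.

To describe the framework, fix $k\ge2$ and let $\mathcal K$ be the cone of functions $g:(0,1)\to\mathbb R$ such that $g^{(k-2)}$ exists and is convex. We observe
$$Y_i=f(x_i)+\varepsilon_i,\qquad 0<x_1<\dots<x_n<1,\qquad f\in\mathcal K .$$
Fix $x_0\in(0,1)$ and $j\in\{0,\dots,k-2\}$. The null hypothesis is
$$\mathrm H_0:\ f^{(j)}(x_0)=y .$$
With $S_n(g)=\sum_i\{Y_i-g(x_i)\}^2$, define
$$T_n(y)=\inf_{g\in\mathcal K:\ g^{(j)}(x_0)=y}S_n(g)-\inf_{g\in\mathcal K}S_n(g),\qquad \hat\sigma_n^2=\frac1n\inf_{g\in\mathcal K}S_n(g).$$
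For Gaussian errors with variance $\sigma^2$, $T_n(y)/\sigma^2$ is twice the log likelihood ratio.

### 1.1 Examples

**Example 1.1 (Convex Regression):** Take $k=2$ and $j=0$. After a change of sign, $T_n(y)$ is the statistic of Doss (2019) for concave regression.

**Example 1.2 (Convex Marginal Cost):** Take $k=3$ and let $f$ be a cost function with convex derivative. Then $j=0$ concerns total cost and $j=1$ concerns marginal cost.

**Example 1.3 ($k$-Monotone Densities):** These are mixtures of the kernels $(t-x)_+^{k-1}$ on $(0,\infty)$. They form the original setting of the gap problem and are treated in Section 3.

**Organization of the Paper:** Section 2 develops the test. Section 3 turns to densities, and Section 4 concludes. Appendix A contains the local analysis, and Appendix B proves the statements of the main text.

**Notation:** Derivatives of order $k-1$ are right derivatives, and derivatives of order $k$ are taken in the sense of distributions. A *knot* of $g\in\mathcal K$ is a point in the support of the measure $g^{(k)}$. We write $\|g\|_n^2=n^{-1}\sum_ig(x_i)^2$, with inner product $\langle\cdot,\cdot\rangle_n$. The process $B$ is a standard two-sided Brownian motion, and $\rightsquigarrow$ denotes convergence in distribution.

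## 2 Test Formulation

### 2.1 Setup

Let $G_n$ be the empirical distribution function of the design.

**Assumption 2.1:** The errors are i.i.d. with mean zero and variance $\sigma^2\in(0,\infty)$.

**Assumption 2.2:** On an open interval $J\ni x_0$ there is a function $G$ with a continuous positive derivative $p$ such that $\sup_J|G_n-G|=o(n^{-1/(2k+1)})$.

**Assumption 2.3:** The function $f\in\mathcal K$ is bounded and is $k$ times continuously differentiable near $x_0$, with $A=f^{(k)}(x_0)>0$.

Assumption 2.2 covers equally spaced designs. It also holds almost surely for i.i.d. designs whose density is continuous and positive near $x_0$. Assumption 2.3 requires smoothness only near $x_0$. The three assumptions are maintained throughout this section.

For $\lambda\in\mathbb R$, define the perturbed optimal value
$$\mathcal L_n(\lambda)=\inf_{g\in\mathcal K}\Big\{\tfrac12S_n(g)+\lambda g^{(j)}(x_0)\Big\}.$$
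The added term changes the data measure $\sum_iY_i\delta_{x_i}$ by a multiple of the $j$th derivative of a point mass at $x_0$. The next proposition characterizes the statistic through this perturbation.

**Proposition 2.1:** For large $n$, the infimum is attained for every $\lambda$. If $\hat g_\lambda$ denotes any minimizer, then
$$\mathcal L_n(\lambda)-\mathcal L_n(0)=\int_0^\lambda\hat g_s^{(j)}(x_0)\,ds,\qquad T_n(y)=2\sup_{\lambda\in\mathbb R}\{\mathcal L_n(\lambda)-\mathcal L_n(0)-\lambda y\}.$$

### 2.2 Test Statistic

Define $h>0$ by $np(x_0)A^2h^{2k+1}=\sigma^2$, and put $\kappa=\sigma^2/(Ah^{k-j})$. The rescaled errors of the perturbed fits are
$$u_{n,\tau}(t)=\frac{(\hat g_{\kappa\tau}-f)(x_0+ht)}{Ah^k},\qquad\tau\in\mathbb R .$$
Their optimality conditions take the following form.

**Definition 2.1:** Let $I\ni0$ be an open interval. Let $a:I\to[1/2,2]$ be continuous, $\mu$ a locally finite measure, $W$ a locally bounded measurable function, and $\tau\in\mathbb R$. A pair $(u,H)$ of continuous functions *solves the local system* with data $(a,\mu,W,\tau)$ if:

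- (S1) $\nu=u^{(k)}+a\,dt$ is a nonnegative measure;
- (S2) $H\ge0$ and $\int H\,d\nu=0$;
- (S3) for all $\varphi\in C_c^\infty(I)$,
$$\int H\varphi^{(k)}dt=\int\varphi u\,d\mu+\int W\varphi'\,dt+\tau\varphi^{(j)}(0).$$

**Proposition 2.2:** Almost surely, for every $\tau$, the system on $I=\mathbb R$ with data $(1,dt,B,\tau)$ has exactly one solution $(u_\tau,H_\tau)$ such that, as $R\to\infty$,
$$\sup_{|t|\le R}|u_\tau(t)|=o(R^k),\qquad\int_{-R}^RH_\tau\,dt=o(R^{2k+1}).$$
The map $m(\tau)=u_\tau^{(j)}(0)$ is continuous, nonincreasing, and onto $\mathbb R$.

The case $\tau=0$ does not involve $j$. It describes the least squares estimator $\hat g_0$.

**Theorem 2.1:** As $n\to\infty$,
$$\left(\frac{\hat g_0^{(i)}(x_0)-f^{(i)}(x_0)}{Ah^{k-i}}\right)_{i=0}^{k-1}\rightsquigarrow\big(u_0^{(i)}(0)\big)_{i=0}^{k-1}.$$
For each fixed $N$, there are at least $N$ knots of $\hat g_0$ on each side of $x_0$ within distance $O_{\mathbb P}(n^{-1/(2k+1)})$.

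For $b\in\mathbb R$, define
$$\mathbb D(b)=2\sup_{\tau\in\mathbb R}\int_0^\tau\{m(s)-b\}\,ds,\qquad\mathbb D=\mathbb D(0).$$
These variables are finite by Proposition 2.2. Their laws depend only on $k$, $j$ and $b$.

**Theorem 2.2:** For every $b\in\mathbb R$,
$$T_n\big(f^{(j)}(x_0)+bAh^{k-j}\big)\big/\hat\sigma_n^2\rightsquigarrow\mathbb D(b).$$
In particular, under $\mathrm H_0$ we have $T_n(y)/\hat\sigma_n^2\rightsquigarrow\mathbb D$ and $T_n(y)\rightsquigarrow\sigma^2\mathbb D$.

**Example 1.1 (Cont.):** For $k=2$ and $j=0$, the last statement is the conjecture of Doss (2019).

### 2.3 Critical Values

The following lemma shows that the rates in Theorem 2.1 are exact and that every level can be attained.

**Lemma 2.1:** We have $\mathbb P(u_0^{(i)}(0)=0)=0$ for $0\le i\le k-1$. The distribution function of $\mathbb D$ is continuous.

Let $c_{1-\alpha}$ be the $1-\alpha$ quantile of $\mathbb D$. We reject $\mathrm H_0$ when $T_n(y)>c_{1-\alpha}\hat\sigma_n^2$. By Theorem 2.2, the law of $\mathbb D$ can be simulated from any one model, for instance $f(x)=x^k$ with an equally spaced design and Gaussian errors.

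### 2.4 Asymptotic Properties

**Theorem 2.3:** Let $\alpha\in(0,1)$.

(i) If $\mathrm H_0$ is true, the rejection probability tends to $\alpha$.

(ii) If $\mathrm H_0$ is false, the rejection probability tends to one.

(iii) The set of values $y$ that are not rejected is an interval of length $O_{\mathbb P}(n^{-(k-j)/(2k+1)})$.

### 2.5 Local Power

**Proposition 2.3:** If $y=f^{(j)}(x_0)+bAh^{k-j}$, the limit inferior of the rejection probability is at least $\mathbb P(\mathbb D(b)>c_{1-\alpha})$. This bound tends to one as $|b|\to\infty$.

## 3 Density Estimation

Let $\mathcal M$ be the cone of functions $g(x)=\int(t-x)_+^{k-1}d\nu(t)$ on $(0,\infty)$, where $\nu$ is a nonnegative measure. Let $P_n$ be the empirical measure of an i.i.d. sample from a distribution $P$ with density $f$.

**Assumption 3.1:** The density $f\in\mathcal M$ is bounded and is $k$ times continuously differentiable near $x_0>0$, with $A=(-1)^kf^{(k)}(x_0)>0$.

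The least squares estimator minimizes $\frac12\int g^2dx-\int g\,dP_n$ over the square integrable members of $\mathcal M$. The maximum likelihood estimator maximizes $\int\log g\,dP_n-\int g\,dx$ over the integrable members. We use the following results of Balabdaoui and Wellner (2010): both estimators exist, are finite mixtures of the kernels, and converge to $f$ uniformly on $[c,\infty)$ almost surely, for every $c>0$.

**Theorem 3.1:** Suppose that Assumption 3.1 holds, and let $\hat g$ be either estimator. Define $h$ by $nA^2h^{2k+1}=f(x_0)$. Then
$$\left(\frac{(-1)^i\{\hat g^{(i)}(x_0)-f^{(i)}(x_0)\}}{Ah^{k-i}}\right)_{i=0}^{k-1}\rightsquigarrow\big(u_0^{(i)}(0)\big)_{i=0}^{k-1}.$$
For each fixed $N$, there are at least $N$ knots of $\hat g$ on each side of $x_0$ within distance $O_{\mathbb P}(n^{-1/(2k+1)})$.

The last statement solves the gap problem for every $k$.

## 4 Conclusion

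We have shown that likelihood ratio inference under a convexity restriction of any order is asymptotically free of nuisance parameters, and we have obtained the pointwise limit theory for every order. Both results come from perturbing the optimal value at one point. They are pointwise in $f$ and require $f^{(k)}(x_0)\neq0$. We have not tabulated $\mathbb D$, and we have not treated likelihood ratios for the derivative of order $k-1$ or for densities.

---

## Appendix A: Auxiliary Results

In Lemmas A.1–A.3, constants $C,c_0>0$ depend only on $k$. Fix $\chi\in C_c^\infty(-3/4,3/4)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1/2,1/2]$.

**Lemma A.1:** If $u^{(k)}\ge-2$ and $|u|\le L^k$ on $[t-L,t+L]$, then $|u^{(i)}(t)|\le CL^{k-i}$ for $i\le k-1$. Moreover, $u^{(k)}$ has total variation at most $CL$ on $[t-L/2,t+L/2]$.

**Proof of Lemma A.1:** Rescale to $t=0$ and $L=1$. Integrate $\chi$ against the nonnegative measure $u^{(k)}+2\,dt$. Integration by parts bounds the result by $C$, which gives the second claim. By Taylor's formula on $[-1/2,1/2]$, $u$ is a polynomial of degree less than $k$ plus a function whose derivatives up to order $k-1$ are bounded by $C$. The polynomial is then bounded there, and so are its coefficients. ∎

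The local system has a scaling property. Given a center $c$ and a scale $R$, replace $u$, $H$, $W$, $\mu$ and $\tau$ by
$$\frac{u(c+R\,\cdot)}{R^k},\quad\frac{H(c+R\,\cdot)}{R^{2k}},\quad\frac{W(c+R\,\cdot)-W(c)}{R^{k+1}},\quad\frac{\mu(c+R\,\cdot)}R,\quad\frac{\tau}{R^{k+1+j}},$$
and $a$ by $a(c+R\,\cdot)$. The system is preserved, except that the last term of (S3) becomes $\tau\varphi^{(j)}(z)$ with $z=-c/R$.

**Lemma A.2:** Let $(u,H)$ solve the system near $[-1,1]$, with the point term at $z$.

(i) The following identity holds:
$$\int\chi u^2d\mu+\int\chi aH\,dt+\tau(\chi u)^{(j)}(z)=\sum_{i=1}^k\binom ki\int H\chi^{(i)}u^{(k-i)}dt-\int W(\chi u)'dt.\tag{A.1}$$

(ii) On $[-1,1]$ we have $H=P+E$. Here $P$ is a polynomial of degree less than $k$, and $(-1)^kE$ is a $k$-fold primitive of $u\mu-W'+(-1)^j\tau\delta_z^{(j)}$ with
$$\sup|E|\le C\{\mu([-1,1])\sup|u|+\sup|W|+|\tau|\}.$$

**Proof of Lemma A.2:** (i) Since $H$ is continuous and $j\le k-2$, mollification extends (S3) to $\varphi=\chi u$. By Leibniz's rule,
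$$(\chi u)^{(k)}=\chi(\nu-a\,dt)+\sum_{i\ge1}\binom ki\chi^{(i)}u^{(k-i)}dt .$$
The integral of $\chi H$ against $\nu$ vanishes by (S2).

(ii) Condition (S3) says that $(-1)^kH^{(k)}$ equals the stated distribution. Integrate $k$ times. ∎

We write $\mathsf P_\eta(c,R)$ for the property
$$\sup_{|t-c|\le R}|u(t)|\le(\eta R)^k,\qquad\int_{c-R}^{c+R}H\,dt\le(\eta R)^{2k+1}.$$
We write $\mathsf N_\eta(c,R)$ for the three conditions
$$\sup_{|t-c|\le R}|W(t)-W(c)|\le\eta^{2k+2}R^{k+1},\qquad\sup_{K}\big|\mu(K)-|K|\big|\le\eta^2R,\qquad|\tau|\le\eta^{2k+2}R^{k+1+j},$$
where $K$ ranges over the subintervals of $[c-R,c+R]$. The next lemma is the central estimate.

**Lemma A.3:** There is $\eta_0\in(0,1/(8k)]$ such that, for all $\eta\le\eta_0$ and every solution near $[c-R,c+R]$,
$$\mathsf P_\eta(c,R)\ \text{ and }\ \mathsf N_\eta(c,R)\quad\Longrightarrow\quad\mathsf P_\eta(c,R/4).$$
If $c=0$ and $\tau u^{(j)}(0)\ge0$, the bound on $|\tau|$ in $\mathsf N_\eta$ is not needed.

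**Proof of Lemma A.3:** Rescale to center $0$ and $R=1$. Lemma A.1 with $L=\eta$ gives $|u^{(i)}|\le C\eta^{k-i}$ on $[-3/4,3/4]$ for $i\le k-1$.

The sum in (A.1) is therefore at most $C\eta\int_{-1}^1H\le C\eta^{2k+2}$. The term involving $W$ is also at most $C\eta^{2k+2}$ in absolute value. The term involving $\tau$ is at least $-C\eta^{2k+2}$, and it is nonnegative in the second case of the lemma. Since $a\ge1/2$,
$$\int_{[-1/2,1/2]}u^2d\mu+\int_{-1/2}^{1/2}H\,dt\le C\eta^{2k+2}.\tag{A.2}$$
For small $\eta$, the right side is below $(\eta/4)^{2k+1}$. This is the required bound on $H$.

Suppose that $|u(t)|>(\eta/4)^k$ for some $|t|\le1/4$. Since $|u'|\le C\eta^{k-1}$, we have $|u|\ge(\eta/4)^k/2$ on a subinterval of $[-1/2,1/2]$ of length $c_0\eta$. Its $\mu$-measure is at least $c_0\eta-\eta^2$. The first integral in (A.2) is then at least a constant times $\eta^{2k+1}$, which is impossible for small $\eta$. ∎

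The iteration can be started from consistency alone.

**Lemma A.4:** Let $(u_n,H_n)$ be solutions near $[-R_n,R_n]$, with $W_n(0)=0$. Suppose that on this interval
$$\sup|u_n|=o(R_n^k),\quad\sup|W_n|=o(R_n^{k+1}),\quad\tau_n=o(R_n^{k+1+j}),\quad\mu_n([-R_n,R_n])=O(R_n).$$
Then, for each $\eta>0$, $\mathsf P_\eta(0,R_n)$ holds for large $n$.

**Proof of Lemma A.4:** Rescale to $R_n=1$. By Lemma A.1, the derivatives of $u_n$ up to order $k-1$ tend to zero uniformly on $[-3/4,3/4]$. So (A.1) gives
$$\int_{-1/2}^{1/2}H_n\le o(1)+o(1)\int_{-1}^1H_n .$$
By Lemma A.2(ii), $H_n$ is uniformly within $o(1)$ of a polynomial of degree less than $k$. All norms on these polynomials are equivalent, so $\int_{-1}^1H_n\le C\int_{-1/2}^{1/2}H_n+o(1)$. The two inequalities give $\int_{-1}^1H_n\to0$. ∎

Let $\mathcal W$ be the set of continuous functions $W$ on $\mathbb R$ with
$$\sup_{c\in\mathbb R}\ \sup_{|t-c|\le1}\frac{|W(t)-W(c)|}{\log(e+|c|)}<\infty .$$
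Almost surely $B\in\mathcal W$. Call a solution on $\mathbb R$ *tame* if $\mathsf P_{\eta_0/2}(0,R)$ holds for all large $R$.

**Lemma A.5:** Let $W\in\mathcal W$. The system with data $(1,dt,W,\tau)$ has at most one tame solution. For this solution, $|u(c)|+\int_{c-1}^{c+1}H$ is bounded by a constant times a power of $\log(e+|c|)$.

**Proof of Lemma A.5:** Constants here may depend on $W$ and $\tau$. For $R\ge\log(e+|c|)$, the oscillation of $W$ on $[c-R,c+R]$ is at most $CR^2$. Since $k\ge2$, $\mathsf N_{\eta_0}(c,R)$ holds for all $R\ge R_c:=C\log(e+|c|)$. Tameness gives $\mathsf P_{\eta_0}(c,4^lR_c)$ for large $l$. Iterating Lemma A.3 gives $\mathsf P_{\eta_0}(c,R_c)$, which proves the growth bound.

Take two tame solutions, and put $v=u_1-u_2$ and $D=H_1-H_2$. By (S3), $v=(-1)^kD^{(k)}$. Thus $D^{(k)}$ and the integrals of $|D|$ over unit intervals grow at most like a power of the logarithm. By Taylor's formula and equivalence of norms on polynomials, the same holds for $D^{(i)}$ for all $i\le k$.

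Let $\chi_R=\chi(\cdot/R)$. Since $v^{(k)}=\nu_1-\nu_2$, integration by parts and (S2) give
$$\int(\chi_RD)^{(k)}D^{(k)}dt=\int\chi_RD\,d(\nu_1-\nu_2)=-\int\chi_RH_1\,d\nu_2-\int\chi_RH_2\,d\nu_1\le0 .$$
Expand the left side by Leibniz's rule. The term with no derivative on $\chi_R$ is $\int\chi_Rv^2$. The term with one derivative is
$$k\int\chi_R'D^{(k-1)}D^{(k)}dt=-\frac k2\int\chi_R''\,(D^{(k-1)})^2dt .$$
So every term except the first carries at least two derivatives of $\chi_R$. Hence $\int\chi_Rv^2\le CR^{-1}(\log R)^C\to0$, and $v=0$.

Now $D$ is a polynomial with logarithmic growth, so it is constant. Also $\nu_1=\nu_2$, and this measure is nonzero by the growth bound on $u$. Since $\int D\,d\nu_1=0$, we get $D=0$. ∎

From now on, set $\eta=\eta_0/8$.

**Lemma A.6:** Let $(u_n,H_n)$ be solutions near $[-R_n,R_n]$, where $R_n\to\infty$. Suppose that $a_n\to1$ and $W_n\to W\in\mathcal W$ locally uniformly, that $\mu_n\to dt$ vaguely, and that $\tau_n\to\tau$. Suppose also that $\mathsf P_\eta(0,R_n)$ holds, and that $\mathsf N_\eta(0,R)$ holds for all $R\in[r,R_n]$, with $r$ fixed. Then:

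(i) $\mathsf P_{\eta_0/2}(0,R)$ holds for all $R\in[r,R_n]$, and each of $(R/2,R)$ and $(-R,-R/2)$ meets the support of $\nu_n$;

(ii) the tame solution $(u,H)$ for $(1,dt,W,\tau)$ exists, and $u_n\to u$ in $C^{k-2}_{\mathrm{loc}}$.

**Proof of Lemma A.6:** (i) By Lemma A.3, $\mathsf P_\eta(0,R')$ holds at every scale $R'=4^{-l}R_n\ge r$. Taking $R'\in[R,4R)$ gives $\mathsf P_{4\eta}(0,R)$.

If $\nu_n$ vanished on $(R/2,R)$, then $u_n^{(k)}\le-1/2$ there. A $k$th difference with step $R/(2k)$ would give $2^k(\eta_0R/2)^k\ge\frac12\{R/(2k)\}^k$. This contradicts $\eta_0\le1/(8k)$. The other interval is treated in the same way.

(ii) By (i) and Lemma A.1, every subsequence has a further subsequence along which $u_n$ converges in $C^{k-2}_{\mathrm{loc}}$ and $\nu_n$ converges vaguely. On each compact interval, the primitive $E_n$ of Lemma A.2(ii) then converges uniformly. The polynomial $P_n$ is bounded, because $\int H_n$ is. So $H_n$ converges locally uniformly along a further subsequence. Conditions (S1)–(S3) and the bounds in (i) pass to the limit. The limit is a tame solution, and it is unique by Lemma A.5. ∎

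**Lemma A.7:** Let $\mathcal T$ be $\mathbb R$ or $\{0\}$, and let $R_n\to\infty$. With probability tending to one, let $(u_{n,\tau},H_{n,\tau})$, $\tau\in\mathcal T$, be random solutions near $[-R_n,R_n]$ with data $(a_n,\mu_n,W_n,\tau)$, where $W_n(0)=0$. Assume that:

(a) $a_n\to1$ locally uniformly and $\mu_n\to dt$ vaguely, in probability;

(b) with probability tending to one, the condition on $\mu_n$ in $\mathsf N_\eta(0,R)$ holds for all $R\in[1,R_n]$;

(c) $W_n\rightsquigarrow B$ locally uniformly, and $\mathbb E\sup_{|t|\le R}W_n(t)^2\le CR$ for $1\le R\le R_n$;

(d) $\sup_{\tau\in\mathcal T,|\tau|\le M}\sup_{|t|\le R_n}|u_{n,\tau}(t)|=o_{\mathbb P}(R_n^k)$ for every $M$.

Then every subsequence has a further subsequence that can be realized on one probability space so that, almost surely, the conclusions of Lemma A.6 hold for every $\tau\in\mathcal T$ and large $n$, with $W=B$ and a finite $r$ depending on $\tau$ and on the outcome.

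**Proof of Lemma A.7:** Let $r_n\ge1$ be the least integer such that the condition on $W_n$ in $\mathsf N_\eta(0,R)$ holds for all $R\in[r_n,R_n]$. By (c) and Markov's inequality over dyadic scales, $\mathbb P(r_n>r)\le Cr^{-2k-1}$. Also $\sup_{|t|\le R_n}|W_n|=o_{\mathbb P}(R_n^{k+1})$.

Pass to a subsequence along which $(W_n,r_n)$ converges in law. Apply Skorokhod's representation to this pair together with the countably many quantities that tend to zero in probability. The remaining variables are carried along by their conditional laws. Almost surely, $r_n$ is bounded and Lemma A.4 gives $\mathsf P_\eta(0,R_n)$ for each $\tau$ and large $n$. Lemma A.6 then applies. ∎

## Appendix B: Proofs

### B.1 Proofs for Section 2

**Lemma B.1:** (i) There is a compact interval $J'$ with $x_0$ in its interior such that, for large $n$, $\sup_{J'}|g^{(i)}|\le C\|g\|_n$ for all $g\in\mathcal K$ and $i\le k-1$.

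(ii) We have $|\langle\varepsilon,g\rangle_n|\le o_{\mathbb P}(1)\|g\|_n$ uniformly over $g\in\mathcal K$.

**Proof of Lemma B.1:** (i) Fix a compact neighborhood $J''\subset J$ of $x_0$. In $J\setminus J''$, choose $k$ disjoint closed intervals to its left and one to its right. Each holds a fraction of the design that is bounded away from zero. So each contains a design point at which $|g|\le C\|g\|_n$.

The $k$th divided differences of $g$ are nonnegative. Hence $g$ minus its polynomial interpolant at $z_1,\dots,z_k$ has the sign of $\prod_l(x-z_l)$. Use first the $k$ left points, and then $k-1$ left points with the right point. This traps $g$ on $J''$ between two polynomials bounded by $C\|g\|_n$. Lemma A.1, applied to a multiple of $g$, bounds the derivatives on a smaller interval.

(ii) A member of $\mathcal K$ has at most $k$ monotone pieces. So the design splits into at most $2k$ runs on which $g$ is monotone and of one sign. Let $Z_n=\max_{l\le l'}|\sum_{i=l}^{l'}\varepsilon_i|/\sqrt{l'-l+1}$. Summation by parts on each run and the Cauchy–Schwarz inequality give
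$$|\langle\varepsilon,g\rangle_n|\le Z_n\sqrt{2k(1+\log n)/n}\;\|g\|_n .$$
For bounded errors, $Z_n=O_{\mathbb P}(\sqrt{\log n})$ by Hoeffding's inequality and a union bound. In general, write $\varepsilon_i$ as a bounded centered variable plus a remainder with arbitrarily small variance. Apply the Cauchy–Schwarz inequality to the remainder. ∎

**Proof of Proposition 2.1:** On $[x_1,x_n]$, each $g\in\mathcal K$ is a polynomial of degree less than $k$ plus $\int(x-t)_+^{k-1}d\nu(t)/(k-1)!$, with $\nu$ finite. Mass in $(x_{n-1},x_n)$ affects the criterion only through $g(x_n)$. Up to a polynomial, mass in $(x_1,x_2)$ affects it only through $g(x_1)$. After rescaling, this mass can be moved to $x_{n-1}$ and $x_2$. So we may take $\nu$ to be supported on $[x_2,x_{n-1}]$.

By Lemma B.1(i), a minimizing sequence is bounded at the design points. The $k$th divided differences at consecutive design points are integrals against $\nu$ of B-splines, whose sum is bounded away from zero on $[x_2,x_{n-1}]$. So $\nu$, and then the polynomial, stay bounded. A weak limit is a minimizer.

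The function $\mathcal L_n$ is finite and concave, and $\hat g_\lambda^{(j)}(x_0)$ is a supergradient at $\lambda$. This gives the first identity. The function $V(y)=\inf\{S_n(g)/2:g\in\mathcal K,\ g^{(j)}(x_0)=y\}$ is convex. It is finite on $\mathbb R$, because $\mathcal K$ contains the polynomials of degree less than $k$. It therefore has a subgradient everywhere, and $V(y)=\sup_\lambda\{\mathcal L_n(\lambda)-\lambda y\}$. ∎

**Lemma B.2:** For small $\delta>0$, the functions $u_{n,\tau}$ satisfy the hypotheses of Lemma A.7 with $\mathcal T=\mathbb R$ and $R_n=\delta/h$. Moreover, $\hat\sigma_n^2\to\sigma^2$ in probability.

**Proof of Lemma B.2:** Put
$$t_i=\frac{x_i-x_0}h,\qquad a_n(t)=\frac{f^{(k)}(x_0+ht)}A,\qquad\mu_n=\frac1{np(x_0)h}\sum_i\delta_{t_i}.$$
Let $W_n$ be the step function with $W_n(0)=0$ and jumps $\varepsilon_i/\{\sigma\sqrt{np(x_0)h}\}$ at $t_i$. Write $u=(g-f)(x_0+h\,\cdot)/(Ah^k)$. Up to a term free of $g$, the criterion defining $\mathcal L_n(\kappa\tau)/\sigma^2$ equals
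$$\tfrac12\int u^2d\mu_n-\int u\,dW_n+\tau u^{(j)}(0).\tag{B.1}$$

At a minimizer, consider the residual functional
$$\rho(\varphi)=\int\varphi\,dW_n-\int\varphi u\,d\mu_n-\tau\varphi^{(j)}(0).$$
Optimality over a cone shows that $\rho\le0$ on the rescaled cone. It also shows that $\rho$ vanishes on polynomials of degree less than $k$ and on the rescaled fit. Define
$$H(t)=-\rho\big((\cdot-t)_+^{k-1}\big)/(k-1)! .$$
This function is continuous and nonnegative. Taylor's formula gives $\rho(\varphi)=-\int H\varphi^{(k)}$. This is (S3), and applying it to the fit gives (S2). Condition (S1) holds because the fit is in $\mathcal K$.

For small $\delta$, Assumptions 2.2 and 2.3 give $a_n\in[1/2,2]$, (a) and (b). Donsker's theorem and Doob's inequality give (c).

For (d), let $v=\hat g_{\kappa\tau}-f$ and compare the criterion at $\hat g_{\kappa\tau}$ and at $f$. Since $\kappa/n\to0$ and $f$ is bounded, Lemma B.1 gives, uniformly in $|\tau|\le M$,
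$$\tfrac12\|v\|_n^2\le\langle\varepsilon,v\rangle_n+\frac{\kappa M}n|v^{(j)}(x_0)|\le o_{\mathbb P}(1)(1+\|v\|_n).$$
So $\|v\|_n\to0$ in probability, which also gives the claim about $\hat\sigma_n^2$. By Lemma B.1(i), the Lipschitz constant of $v$ on $J'$ is $O_{\mathbb P}(1)$. Together with Assumption 2.2, this gives $\sup_{J'}|v|\to0$ in probability, which is (d). ∎

**Proof of Proposition 2.2:** Apply Lemmas B.2 and A.7 to any model satisfying the assumptions. They give a tame solution for every $\tau$, almost surely. By Lemma A.5 it satisfies the growth conditions. Conversely, those conditions imply tameness, so the solution is unique. The solution map has a Borel graph and is therefore measurable.

The function $m$ is a pointwise limit of the nonincreasing functions $\tau\mapsto u_{n,\tau}^{(j)}(0)$. It is continuous by Lemma A.6, applied to $u_{\tau_n}$ with $\tau_n\to\tau$ and $R_n$ large enough.

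To see that $m$ is onto, fix $b$. The pair $(u_\tau-bt^j/j!,\,H_\tau)$ solves the system with $W(t)=B(t)-bt^{j+1}/(j+1)!$. The condition on $W$ in $\mathsf N_\eta(0,R)$ holds for all $R\ge r$, where $r$ does not depend on $\tau$.

Suppose that $\tau\{m(\tau)-b\}\ge0$. The second part of Lemma A.3, iterated from large scales, gives $\mathsf P_\eta(0,r)$ for this pair. Now use (S3) with a fixed $\varphi\in C_c^\infty(-r,r)$ such that $\varphi^{(j)}(0)=1$. It bounds $|\tau|$ by a number that does not depend on $\tau$. Hence $m(\tau)<b$ for large positive $\tau$, and $m(\tau)>b$ for large negative $\tau$. ∎

**Proof of Theorem 2.1:** Use the representation in Lemma A.7. Then $u_{n,0}\to u_0$ in $C^{k-2}_{\mathrm{loc}}$, which handles $i\le k-2$.

By uniqueness, $u_0(c+\cdot)$ is the solution for the path $B(c+\cdot)-B(c)$. So $u_0$ is a stationary process. Since $u_0^{(k-1)}$ has at most countably many jumps, it is almost surely continuous at $0$. The functions $u_{n,0}^{(k-2)}(t)+t^2$ are convex near $0$ and converge, so their derivatives at $0$ converge. This handles $i=k-1$.

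The limit law is the same along every subsequence. The claim about knots follows from Lemma A.6(i) at the scales $r,2r,\dots,2^Nr$. ∎

**Proof of Theorem 2.2:** Let $\Lambda_n(\tau)=\int_0^\tau u_{n,s}^{(j)}(0)\,ds$. Proposition 2.1 becomes
$$T_n\big(f^{(j)}(x_0)+bAh^{k-j}\big)/\sigma^2=2\sup_\tau\{\Lambda_n(\tau)-b\tau\}.\tag{B.2}$$
In the representation of Lemma A.7, the monotone integrands converge pointwise to $m$. So $\Lambda_n\to\int_0^{\cdot}m$ locally uniformly.

Choose $M$ with $m(M)<b<m(-M)$. By concavity, for large $n$ the supremum in (B.2) is attained in $[-M,M]$. It therefore converges to $\mathbb D(b)/2$. Lemma B.2 allows us to replace $\sigma^2$ by $\hat\sigma_n^2$. ∎

**Proof of Lemma 2.1:** Suppose that $E=\{t:u_0^{(i)}(t)=0\}$ has positive Lebesgue measure. A derivative vanishes almost everywhere on a level set of the function. Applying this repeatedly shows that the absolutely continuous part of $u_0^{(k)}$ vanishes almost everywhere on $E$. So $\nu$ has density one there, and (S2) gives $H_0=0$ almost everywhere on $E$.

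By (S3), $(-1)^kH_0^{(k-1)}(t)=\int_0^tu_0-B(t)+\text{const}$. The left side vanishes almost everywhere on $E$. Thus $B$ agrees with a $C^1$ function on a set of positive measure. At a density point $t$ of this set, the fraction of $s\in[0,\epsilon]$ with $|B(t+s)-B(t)|\le\epsilon^{3/4}$ tends to one as $\epsilon\downarrow0$.

For fixed $t$, however, the expectation of this fraction tends to zero. By Fatou's lemma and Fubini's theorem, $E$ is almost surely a null set. Stationarity gives the first claim.

For the second claim, let $\tau_*$ be the smallest zero of $m$. Fix $\varphi\in C_c^\infty(\mathbb R)$ and put $\Phi(t)=\int_0^t\varphi$. In the regression model, add $sAh^k\varphi(t_i)$ to $Y_i$. This adds $-s\int\varphi u\,d\mu_n$ to (B.1). The change in the errors is $o(1)$ in $\|\cdot\|_n$, and the change in $W_n$ converges uniformly to $s\Phi$. The proofs of Lemmas B.2 and A.7 therefore apply to all $(\tau,s)$ at once.

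The minimum of the modified criterion is concave in $(\tau,s)$. Subtract its value at $(0,0)$ and pass to the limit, as in the proof of Theorem 2.2. We obtain a concave function $\Lambda(\tau,s)$ with supergradient
$$\Big(u_{\tau,s}^{(j)}(0),\ -\int\varphi u_{\tau,s}\,dt\Big),$$
where $u_{\tau,s}$ is the solution for the path $B+s\Phi$. The value of $\mathbb D$ at that path is
$$\psi(s)=2\Big\{\max_\tau\Lambda(\tau,s)-\Lambda(0,s)\Big\}.$$
Both terms in braces are concave in $s$. Outside a countable set of $s$, we therefore have $\psi'(s)=2q(s)$, where $q(s)$ is the value of $\int\varphi(u_0-u_{\tau_*})\,dt$ at the path $B+s\Phi$.

For any $c$, a point of $\{\psi=c\}$ at which $\psi'\ne0$ is isolated in that set. So $\{s:\psi(s)=c,\ q(s)\ne0\}$ is countable. The laws of $B+s\Phi$ and $B$ are equivalent by the Cameron–Martin theorem. Fubini's theorem then gives
$$\mathbb P\Big(\mathbb D=c,\ \int\varphi(u_0-u_{\tau_*})\,dt\ne0\Big)=0 .$$
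Let $\varphi$ run through a countable family that separates continuous functions. On $\{\mathbb D=c\}$ we get $u_0=u_{\tau_*}$ almost surely, and hence $u_0^{(j)}(0)=0$. This event has probability zero by the first claim. ∎

**Proof of Theorem 2.3:** Part (i) follows from Theorem 2.2 and Lemma 2.1. For the other parts, write $y=f^{(j)}(x_0)+bAh^{k-j}$. Taking $\tau=\pm1$ in (B.2) gives
$$T_n(y)/\sigma^2\ge2|b|-2\max\{|\Lambda_n(1)|,|\Lambda_n(-1)|\}=2|b|-O_{\mathbb P}(1),$$
uniformly in $b$. A fixed false value has $|b|\to\infty$, which proves (ii). All values that are not rejected have $|b|=O_{\mathbb P}(1)$. They form an interval because $T_n$ is convex, which proves (iii). ∎

**Proof of Proposition 2.3:** The first claim follows from Theorem 2.2 and the portmanteau theorem. The second follows from $\mathbb D(b)\ge2|b|-2\int_{-1}^1|m|$. ∎

### B.2 Proofs for Section 3

**Proof of Theorem 3.1:** Assumption 3.1 implies $f(x_0)>0$. Use the coordinate $t=(x_0-x)/h$, and put
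$$u_n(t)=\frac{(\hat g-f)(x_0-ht)}{Ah^k},\qquad a_n(t)=\frac{(-1)^kf^{(k)}(x_0-ht)}A .$$
Then (S1) holds. The residual functionals of the least squares and maximum likelihood estimators are
$$\rho(g)=\int g\,dP_n-\int g\hat g\,dx\qquad\text{and}\qquad\rho(g)=f(x_0)\Big\{\int\frac g{\hat g}\,dP_n-\int g\,dx\Big\}.$$
Each is nonpositive on the kernels and vanishes at $\hat g$. As in Lemma B.2, evaluating $-\rho/(Ah^{k+1})$ on the rescaled kernels gives a continuous function $H\ge0$ that satisfies (S2).

For a test function supported near $x_0$ and written as $\varphi(t)$, we have
$$\frac{\rho(\varphi)}{Ah^{k+1}}=\int\varphi\,dW_n-\int\varphi u_n\,d\mu_n .$$
For least squares, $\mu_n=dt$ and $dW_n=d(P_n-P)/(Ah^{k+1})$. For maximum likelihood,
$$d\mu_n=\frac{f(x_0)}{hf\hat g}\,dP_n,\qquad dW_n=\frac{f(x_0)}{Ah^{k+1}f}\,d(P_n-P).$$
In both cases the measures are carried to the coordinate $t$, and $W_n(0)=0$. Thus (S3) holds with $\tau=0$.

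We check Lemma A.7 with $R_n=\delta/h$ and $\delta$ small. Uniform consistency of $\hat g$ gives (d). It also gives (a) and (b), because $f$ and $f^{(k)}$ are continuous near $x_0$ and the empirical distribution function has uniform error $O_{\mathbb P}(n^{-1/2})=o_{\mathbb P}(h)$.

The choice of $h$ makes the covariance of $W_n$ converge to that of $B$. Since $nh\to\infty$, the functional central limit theorem for VC classes gives $W_n\rightsquigarrow B$ (van der Vaart and Wellner, 1996, Theorem 2.11.22). The moment bound in (c) follows from their Theorem 2.14.1, which bounds the second moment of the supremum by a constant times that of the envelope. The proof of Theorem 2.1 now applies. The factor $(-1)^i$ comes from reversing the coordinate. ∎
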